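\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algspec}[theorem]{Algorithm}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\orb}{\chi^{\mathrm{orb}}}

\title{Isomorphism Preserving Iterative Compaction and Canonically Labelling Graphs with an Excluded Minor in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm which computes a canonical labelling of an $n$-vertex graph with no $K_h$ minor in time $f(h)\,n$. So isomorphism can be tested in linear time on every proper minor-closed class. Hopcroft and Wong obtained such a test for planar graphs in 1974. For a general excluded minor, the best previous bound was $f(h)\,n^{O(1)}$.

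The algorithm uses iterative compaction. Each step removes a constant fraction of the graph, treats isomorphic inputs alike, creates no $K_h$ minor, and stores what it removes in colours. A step either applies local rules found by exhaustive search, or removes pieces which are small, ring-like or torus-like. It computes neither a tree decomposition nor an embedding.

To prove that some step always makes progress, we take a local limit of a sequence of counterexamples and study its automorphism group. For this reason we obtain no explicit bound on $f$.
\end{abstract}

\section{The Introduction}

An \emph{iterative compaction} algorithm replaces its input by a sequence of graphs, each a constant fraction smaller than the one before. It solves the problem on the last graph and carries the solution back along the sequence. If every step takes linear time then so does the whole algorithm. Kawarabayashi, Li and Reed \cite{klr} gave a compaction step which preserves 3-connectivity, and used it to find two disjoint rooted paths in linear time. They name isomorphism testing as another problem where connectivity helps, since a 3-connected planar graph has only one embedding.

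Here we give a compaction step which preserves the isomorphism type, and show that it works on every class with an excluded minor.

\paragraph{Compacting without making choices.} The compactor of \cite{klr} starts from a greedily chosen matching. An isomorphism test cannot do this, because two copies of a graph must be compacted in the same way. In a cycle, or in a square toroidal grid, there is nothing to base a choice on. A subtler example is a long cylinder tiled by diamonds. Most of its vertices can be told apart by their distances from the ends. Yet every edge lies on a zigzag cycle all of whose edges are equivalent, so no matching can be singled out. Moreover, in a graph with an excluded minor such pieces come with apex vertices, vortices and small attachments, which may have symmetries of their own.

\subsection{Our result}

A \emph{canonical labelling} orders the vertices of each graph in such a way that isomorphic graphs become the same labelled graph. We work on a RAM with words of $O(\log n)$ bits.

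\begin{theorem}\label{main}
There are a function $f$ and a deterministic algorithm which computes a canonical labelling of any graph, and which runs in time $f(h)\,n$ on $n$-vertex graphs with no $K_h$ minor. In particular, on every proper minor-closed class we can test isomorphism, and find an isomorphism if there is one, in linear time.
\end{theorem}

The algorithm is not told $h$. It accepts colours on vertices and edges, given as integers of size $O(n)$. Write $\|G\|=|V(G)|+|E(G)|$, and call a procedure \emph{invariant} if isomorphic inputs give isomorphic output graphs and identical output tables. The theorem rests on the following subroutine.

\begin{algspec}\label{compactor}
\textsc{Canonical Compactor}\\
\emph{Input:} A coloured graph $G$ and an integer $j$.\\
\emph{Output:} Invariantly, either failure, or a table and a coloured graph $G'$ such that:
\begin{enumerate}
\item[(i)] $\|G'\|\le(1-1/j)\|G\|$,
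\item[(ii)] for every $h\ge4$, if $G$ has no $K_h$ minor then neither has $G'$, and
\item[(iii)] any ordering of $V(G')$ can be turned in linear time into an ordering of $V(G)$, so that the labelled graph $G$ depends only on the labelled graph $G'$ and the table.
\end{enumerate}
\emph{Running time:} $O(\|G\|)$ for fixed $j$.
\end{algspec}

\begin{theorem}\label{progress}
For every $h$ there is a $j$ such that \textsc{Canonical Compactor} succeeds on every coloured graph with more than $j$ vertices and no $K_h$ minor.
\end{theorem}

\paragraph{Our algorithm.} We first refine the colours until nearby vertices of the same colour have isomorphic surroundings. Each vertex then searches for a bounded modification which can be made at all such vertices at once, and which can be undone from a note left in the colours. Separately, we recognise pieces which are periodic in one or two directions, label them directly, and replace them by small gadgets.

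Suppose that neither operation makes progress. Then a sequence of counterexamples converges to an infinite graph whose colour classes are the orbits of its automorphism group. If this graph has arbitrarily large sets with boundedly many neighbours, uncrossing shows that it is periodic in one direction. Otherwise we find a planar patch whose faces are preserved by the automorphisms. Its quotient is an orbifold of bounded complexity. This yields a legal modification unless the graph is periodic in two directions.

\paragraph{Paper structure.} Section \ref{preserving} defines the modifications and shows that they are safe. Section \ref{algorithm} describes the compactor. Section \ref{details}, which is the bulk of the paper, proves Theorem \ref{progress}. Section \ref{uncompaction} describes uncompaction and deduces Theorem \ref{main}.

\subsection{Previous Work on Isomorphism}

Linear time tests are classical for trees \cite{ahu} and planar graphs \cite{hw}. Kawarabayashi \cite{kaw} announced one for graphs of bounded genus, and there is one for maps on a fixed surface \cite{kmnz}. For tree width $k$, Lokshtanov, Pilipczuk, Pilipczuk and Saurabh \cite{lppstw} obtained time $2^{O(k^5\log k)}n^5$.

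For graphs with no $K_h$ minor, Ponomarenko \cite{pon} obtained time $n^{f(h)}$, and Grohe, Neuen and Wiebking \cite{gnw} obtained $n^{\mathrm{polylog}\,h}$. The closest result to ours is the $f(h)\,n^{O(1)}$ canonical labelling algorithm of \cite{lpps}, where again $f$ is not shown to be computable. Minor testing \cite{kps} and the Robertson--Seymour decomposition \cite{hj} have algorithms running in time $n^{1+o(1)}$. We use the decomposition only in the analysis.

Several of our ideas have a history. Reducing until only a very regular graph remains is the method of \cite{hw,kmnz}. Finite sets of local reduction rules appear in \cite{acps}, and \cite{lpps} replaces pieces with a small boundary by small representatives. That symmetric graphs with an excluded minor resemble rings or tori goes back to Babai \cite{babai} and Thomassen \cite{thomassen}; see also \cite{dm}. Our limit is in the spirit of Benjamini and Schramm \cite{bs}. Lemma \ref{nottwoended} is a local-to-global argument like those in \cite{dlst}. Our treatment of 3-cuts is related to \cite{grohe}, and Lemma \ref{patch} to the uniqueness of highly representative embeddings \cite{st}.

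\section{Preserving Isomorphism Type and Excluded Minors}\label{preserving}

Our graphs are simple. They carry colours on vertices and on ordered pairs of adjacent vertices, and isomorphisms preserve these. The colour of a vertex is its \emph{name}. For a vertex set $X$, $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$. The \emph{piece} on $X$ consists of $X$, $N(X)$ and the edges with an end in $X$.

\subsection{Sites and records}

\begin{definition}
A \emph{site} is a non-empty vertex set $X$ with one of two instructions.

\emph{Replace.} Delete $X$ and insert a coloured graph $Y$ on $N(X)$ and some new vertices. The graph $Y$ must be smaller than the piece on $X$, and must be a minor of it in which every $v\in N(X)$ lies in the branch set of $v$. An edge of $Y$ between two old vertices is inserted only if it is absent, and then gets a reserved colour.

\emph{Merge.} Drop some, possibly none, of the edges leaving $X$, and identify $X$ to one new vertex. Either $|X|\ge2$ or some edge must be dropped. Each edge at the new vertex is coloured with the list of colours and end names of the edges it represents.

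In both cases the new vertices get names from a reserved palette.
\end{definition}

Let $G'$ arise from $G$ by carrying out a family of disjoint sites. The \emph{support} of a site consists of its new vertices and the image of $N(X)$ in $G'$. The family is \emph{admissible} if:
\begin{enumerate}
\item[(S1)] adjacent sites $X,X'$ are both merged, and no two edges from $X$ to $X'$ have the same ordered pair of end names,
\item[(S2)] every merged site $X$ is connected or has two \emph{helpers}, which are vertices in no site that are adjacent to all of $X$, remain adjacent to its image, and have degree at most 2 in $G'$, and
\item[(S3)] different sites have different supports.
\end{enumerate}

The \emph{record} of a site consists of $X$, the support, and the edges of $G$ with an end in $X$. An end lying in another site is replaced by its image, and the edge is tagged with the old name of that end. We consider records up to isomorphisms fixing the support. By (S1), the two entries for an edge between sites can be paired up, so we have:

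\begin{observation}\label{recover}
$G$ can be rebuilt from $G'$ and the records.
\end{observation}

\begin{lemma}\label{safe}
Carrying out an admissible family of $m$ sites decreases $\|G\|$ by at least $m/2$. For $h\ge4$ it creates no $K_h$ minor.
\end{lemma}

\begin{proof}
Every site saves a vertex or an edge, and a saved edge belongs to at most two sites. Every disconnected merged site has two helpers, and a helper serves at most two sites. By Hall's theorem we can give each such site its own helper. Contracting each of these helpers into the image of its site turns $G'$ into a minor of $G$. Contracting an edge at a vertex of degree at most 2 cannot destroy a $K_h$ minor.
\end{proof}

Helpers deal with the diamond cylinder. There we merge the top and bottom vertices of each diamond in one row. The result is invariant, although the assignment of helpers is not.

\subsection{Views and rules}

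Let $v$ have degree at most $D$. The \emph{inner} vertices of the \emph{$(D,t)$-view} of $v$ are those reachable from $v$ by a path of length at most $t$ all of whose vertices have degree at most $D$. The view is the piece on the inner vertices, with $v$ and the inner vertices marked. The \emph{$t$-view} is the $(t,t)$-view. Given a parameter $q$, the \emph{wide view} is the $(q,20q^2)$-view.

\begin{definition}
$G$ is \emph{$q$-stable} if the name of a vertex $v$ determines $\min(\deg v,q+1)$, and every inner vertex of the wide view of $v$ which has the same name as $v$ has a wide view isomorphic to that of $v$.
\end{definition}

Let $G$ be $q$-stable and $t\le q$. A \emph{rule of range $t$} at a vertex $z$ is a non-empty set of sites, consisting of inner vertices of the $t$-view of $z$, which is preserved by the automorphisms of that view. It may use $t$ reserved colours, and may add an edge between old vertices only if both have degree at most $t$.

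The rule transfers unambiguously to every inner vertex of the wide view of $z$ which has the name of $z$. Imagine applying it at all these vertices, to get $G'$. An \emph{anchor} is a vertex of $G'$ which is new or had degree at most $t$ in $G$. The \emph{window} of an anchor is defined like its $t$-view in $G'$, using paths of anchors. The rule is \emph{valid} if for each of its sites at $z$:
\begin{enumerate}
\item[(V1)] the site is equal to or disjoint from each other site, (S1)--(S3) hold for it, and its support contains an anchor, and
\item[(V2)] for every anchor $w$ in its support, all supports containing $w$ lie in the window of $w$, and every automorphism of this window preserves the set of their records.
\end{enumerate}
A \emph{candidate} is a vertex with a valid rule. An edge between anchors corresponds to a path of length at most $4t+1$ in $G$. So validity depends only on the wide view, and for fixed $q$ we can list the valid rules at $z$ in constant time.

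\subsection{Rings and crystals}

A \emph{$D$-component} is a component $K$ of the subgraph induced by the vertices of degree at most $D$. We write $S=N(K)$, and $K^+$ for the piece on $K$.

We call $K$ a \emph{ring} if every breadth first search layer of $K$, from every starting vertex, has at most $D$ vertices, and the automorphisms of $K^+$ fixing $S$ pointwise have at most $D$ orbits on $K$. In particular $K$ is a ring if $|K|\le D$.

Consider tuples of at most $D$ vertices which list all of $S$ and at least one vertex of $K$, with the entries in $K$ pairwise within distance $D$ in $K$. The \emph{type} of a tuple, or of a pair of tuples, is the isomorphism type of the union of the $D$-views of its entries in $K$, with the entries marked. We call $K$ a \emph{crystal} if the set $\Omega$ of all tuples of some type, which we call \emph{frames}, satisfies the following.
\begin{enumerate}
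\item[(C1)] The set $Z$ of vertices of $K$ which lie in frames is a non-empty union of name classes of $K$. Every component of $K-Z$ has fewer than $D$ vertices, and its neighbours lie in one frame. Every edge of $K[Z]$ lies in a frame.
\item[(C2)] Call the type $g$ of a pair of frames which meet in $K$ a \emph{generator}. For every frame $\omega$ there is exactly one frame $\omega g$ such that $(\omega,\omega g)$ has type $g$.
\item[(C3)] There are words $a,b$ of length at most $D$ in the generators which commute as permutations of $\Omega$, such that $\langle a,b\rangle$ has at most $D$ orbits. For each generator $g$, both $g^{-1}ag$ and $g^{-1}bg$ equal words of length at most $D$ in $a^{\pm1},b^{\pm1}$.
\end{enumerate}

We say $K$ is \emph{easy} if it is a ring or a crystal, $|S|\le D$, and every ball of radius $D$ in $K$ contains a neighbour of each vertex of $S$.

\begin{lemma}\label{easy}
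For fixed $D$, in time $O(|K|)$ we can decide if $K$ is easy and, if so, canonically label $K^+$ relative to each ordering of $S$.
\end{lemma}

\begin{proof}
Fix the ordering of $S$.

\emph{Rings.} Suppose the layers from $v$ have at most $D$ vertices. Ordering each layer gives a string whose $k$th letter describes the $k$th layer and its edges to $S$ and to the previous layer. We find the least such string in one pass, keeping the orderings of the current layer which attain the least prefix, and then trace back. Two starting vertices give the same string precisely if they lie in the same orbit.

We do this for each $v$ in an arbitrary ball of radius $D$. As $K$ is connected, this ball meets all the orbits or more than $D$ of them. So we can recognise a ring, and the least string found is canonical.

\emph{Crystals.} Every vertex is within distance $D$ of a frame, so there are boundedly many choices for the type and for $a,b$. We test each in linear time and take the least which works. The generators generate a permutation group $P$ on $\Omega$. It is transitive by (C1), and $T=\langle a,b\rangle$ is normal in it.

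The \emph{signature} of a frame $\omega$ consists of the order in which it lists $S$ and, for every word $g$ of length at most $2D$, the set $\{(k,l):\omega g=\omega a^kb^l\}$. For the empty word this set is a lattice, and otherwise it is empty or a coset of that lattice. By walking along the $a$-cycles of a $T$-orbit we find the Hermite basis of its lattice and coordinates for all its frames. So we get all the signatures in linear time.

By Schreier's lemma, the stabiliser of the block $\omega T$ is generated by words of length at most $2D$. Hence $P_\omega$ is generated by its elements of the form $ga^kb^l$ with $|g|\le2D$. So frames $\omega,\omega'$ with the same signature have the same stabiliser, and $\omega x\mapsto\omega'x$ is a bijection of $\Omega$ commuting with $P$. This bijection preserves the types of overlapping pairs, so it induces a permutation of $Z$ and fixes $S$. By (C1) it extends to an automorphism of $K^+$.

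Thus we may start from any frame of least signature. Breadth first search on $\Omega$ orders $Z$. We then sort the components of $K-Z$ by their least descriptions relative to $Z\cup S$.
\end{proof}

\section{The Compaction Algorithm}\label{algorithm}

We begin by making $G$ stable. Ordinary colour refinement would cost a logarithmic factor. We avoid it by renaming a vertex only when this separates it from a vertex nearby.

\begin{lemma}\label{naming}
For fixed $q$, we can invariantly refine the names of $G$ so that it is $q$-stable, in linear time.
\end{lemma}

\begin{proof}
Add the truncated degrees to the names and proceed in rounds. In each round, every vertex $v$ which violates stability is renamed by the number of the round and the isomorphism type of its wide view. Different names never become equal. Each renaming separates $v$ from an inner vertex of its wide view, so $v$ is renamed boundedly often. After the first round we only examine vertices near those just renamed. So the total work is linear, provided we can turn the new names into integers.

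A new name has boundedly many \emph{listings}, one for each ordering of the view. We write a listing as nested pairs, starting with the round number, whose other entries are integers and earlier names. Within a round we detect equal pairs, and hence equal names, by bucket passes over a reusable array. This gives temporary numbers.

At the end we number all integers, pairs and names invariantly, using a queue which initially holds the integers in order. When $x$ leaves the queue it gets the next number. Every pair $(x,y)$ or $(y,x)$ with $y$ unnumbered is then appended to a left or right list of $y$. Next we add to the queue the two lists of $x$, the pair $(x,x)$ if it exists, and the name listed by $x$ if there is one and it has not been queued. Each list is sorted by the numbers of the partners, so the resulting order is invariant.
\end{proof}

The following two steps are applied to a $q$-stable graph. Each ends by sorting the colours it has made, in linear time \cite{ahu}, and replacing them by their ranks. The sorted list goes into the table.

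\begin{algspec}
\textsc{Local Step}\\
\emph{Input:} A $q$-stable graph $G$ with $m$ candidates.\\
\emph{Output:} A graph $G'$ with $\|G'\|\le\|G\|-c_qm$, where $c_q>0$.\\
\emph{Running time:} $O(\|G\|)$ for fixed $q$.\\
\emph{Description:} Let $\Delta$ bound the size of a wide view. Given a set $\mathcal P$ of names, call a candidate \emph{active} if its name is in $\mathcal P$ and no other name in $\mathcal P$ occurs on an inner vertex of its wide view. A random $\mathcal P$ makes each candidate active with probability at least $2^{-\Delta}$. Treating the names in increasing order by the method of conditional expectations, we find a $\mathcal P$ with at least $2^{-\Delta}m$ active vertices.

Each active vertex $z$ applies its lexicographically least valid rule. By stability, the active inner vertices of its wide view are exactly those with its name, and they all use the same rule. So the sites form an admissible family. Each site comes from at most $\Delta$ vertices, and Lemma \ref{safe} gives the size bound.

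Finally, each anchor $w$ in a support appends to its name the range of its rule and the isomorphism type of its window together with the records whose supports contain $w$.
\end{algspec}

A \emph{$D$-bundle} is the set of all easy $D$-components with a given neighbourhood. It is \emph{large} if it has at least $b(D)=2(D+1)!\,(D+1)^{2D}$ vertices.

\begin{algspec}
\textsc{Bundle Step}\\
\emph{Input:} A $q$-stable graph $G$ and $D\le q$, with $m$ vertices in large $D$-bundles.\\
\emph{Output:} A minor $G'$ of $G$ with $\|G'\|\le\|G\|-m/2$.\\
\emph{Running time:} $O(\|G\|)$ for fixed $q$.\\
\emph{Description:} Consider a large bundle with neighbourhood $S$. For each ordering of $S$, label its components by Lemma \ref{easy} and sort their descriptions to obtain a code. Let $\kappa$ be the least code. Delete the bundle. For each ordering with code $\kappa$, insert a new vertex named $\kappa$ and join it to all of $S$, colouring the edges to show the ordering.

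The bundle contains $D!$ disjoint balls of radius $D$, each adjacent to all of $S$, so the result is a minor of $G$. We insert at most $(D+1)!$ vertices and edges per bundle.
\end{algspec}

\textsc{Canonical Compactor} tries every $q\le j$. It makes $G$ $q$-stable, tries \textsc{Local Step}, and tries \textsc{Bundle Step} for every $D\le q$. It returns the first result satisfying (i), and fails if there is none. We have proved (ii). We prove (iii) in Section \ref{uncompaction}.

\section{The Compaction Details}\label{details}

This section proves Theorem \ref{progress}. Fix $h$. We need the following facts, where $H$ is any graph with no $K_h$ minor and constants depend on $h$.
\begin{enumerate}
\item[(T1)] $H$ has at most $d|V(H)|$ edges, for a constant $d$ \cite{thomason}. For $Z\subseteq V(H)$, the components of $H-Z$ have $O(|Z|+1)$ different neighbourhoods, and $O(|Z|)$ of them have $h$ or more neighbours (see \cite{kim}).
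\item[(T2)] For every $\epsilon>0$, we can delete at most $\epsilon|V(H)|$ vertices so that every component has at most $c(\epsilon)$ vertices \cite{ast}.
\item[(T3)] If $H-Z$ has tree width at most $w$, then $V(H)$ can be partitioned into a set of $O_w(|Z|)$ vertices containing $Z$, and $O_w(|Z|+1)$ sets with $O_w(1)$ neighbours each \cite{kim}.
\item[(T4)] In any infinite sequence of graphs with vertex labels from a finite set, some graph is a minor of a later one, with each branch set containing a vertex of the right label \cite{gm23}.
\item[(T5)] For a constant $\alpha$, $H$ has a rooted tree decomposition $(V_t)$ of the following kind (\cite{gm16}, in the form of \cite[Theorem 4]{dkmw}). Each $V_t$ contains a set $A_t$ of at most $\alpha$ \emph{apices}, which includes its intersection with its parent. The torso minus $A_t$ consists of a graph embedded in a surface $\Sigma_t$ and of vortices. The surface has Euler genus at most $\alpha$ and between 1 and $\alpha$ boundary circles, called \emph{cuffs}. The vortex at a cuff has a path decomposition with bags of size at most $\alpha$, indexed in order by the vertices on the cuff, each of which lies in its own bag. The intersection of $V_t-A_t$ with a child lies in a vortex bag, or in a vertex, edge or facial triangle of the embedded graph.
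\end{enumerate}

\subsection{A limit of counterexamples}

Suppose Theorem \ref{progress} is false. Then for every $i$ there is a graph $G_i$, with $n_i>i$ vertices and no $K_h$ minor, on which the compactor fails for $j=i$.

Once $G_i$ is made $q$-stable, call a vertex \emph{reducible} if it is a candidate or lies in a large $D$-bundle with $D\le q$. For fixed $q$ there are $o(n_i)$ reducible vertices. So we can let $q_i\to\infty$ so slowly that only $o(n_i)$ vertices have a reducible inner vertex in their $q_i$-view. From now on $G_i$ is $q_i$-stable.

\paragraph{Choosing roots.} Fix $\ell$, put $D=\ell+h$, and delete a set $Z$ given by (T2) with $\epsilon$ small in terms of $\ell$. At most $n_i/\ell$ components have more than $\ell$ vertices, and $O(\epsilon n_i)$ have $h$ or more neighbours. If $b(D)$ of the others share a neighbourhood then they are easy $D$-components and lie in a large bundle. So by (T1) there are at most $2n_i/\ell$ components when $i$ is large.

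Contracting these components and using (T1) again, we see that the sum of $|N(F)|+1$ over the components $F$ is $O(n_i/\ell)$. So all but $O(kn_i/\ell)$ vertices lie in a connected set $F$ of bounded size with $|N(F)|+1\le|F|/k$. Taking $\ell$ much larger than $k2^k$ for each $k$, we can choose roots $o_i\in V(G_i)$ with two properties. No inner vertex of the $q_i$-view of $o_i$ is reducible. For each $k$ and all large $i$, $o_i$ lies in such a set $F$, of size bounded in terms of $k$.

\paragraph{The limit.} Pass to a subsequence in which, for every $t$, the $t$-view of $o_i$ is eventually constant up to a renaming of colours. Let $L$ be the union of these views. A vertex of $L$ is \emph{ordinary} if it is inner in one of the views, and is a \emph{hub} otherwise. The degree of a hub in $G_i$ tends to infinity. The ordinary vertices induce a connected, locally finite graph $L_0$, and $L$ has no $K_h$ minor. Let $\Gamma$ be the automorphism group of $L$. A \emph{translate} is an image under $\Gamma$.

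By K\H{o}nig's lemma, given ordinary vertices $u,v$ and a number $\ell$, every isomorphism between sufficiently large views of $u$ and $v$ agrees on the $\ell$-view with an element of $\Gamma$. We refer to this as \emph{compactness}.

\begin{definition}
A \emph{move} is a non-empty, $\Gamma$-invariant, admissible family of finite sites in $L_0$, with finitely many orbits, which adds no edge between a hub and an old vertex. In the resulting graph $L'$, the new and ordinary vertices must induce a connected graph adjacent to every hub. Finally, every automorphism of $L'$ must preserve the set of records.
\end{definition}

\begin{lemma}\label{limit}
$L$ has the following properties.
\begin{enumerate}
\item[(L1)] Ordinary vertices with the same name lie in the same orbit of $\Gamma$.
\item[(L2)] There are finite sets $F\subseteq V(L_0)$ with $(|N(F)|+1)/|F|$ arbitrarily small.
\item[(L3)] Let $M$ be a component of the subgraph of $L_0$ induced by finitely many names, and let $M_i$ be the corresponding component in $G_i$. For every $t$ and all large $i$, each vertex of $M_i$ has the same $t$-view as some vertex of $M$.
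\item[(L4)] For all $k$ and $\ell$, the sets $X\subseteq V(L_0)$ with $|N(X)|\le k$ whose components have at most $\ell$ vertices have bounded size.
\item[(L5)] $L$ has no move.
\end{enumerate}
\end{lemma}

\begin{proof}
Stability and compactness give (L1), and the choice of roots gives (L2).

For (L3), fix a representative in $M$ of each of its names. Choose $c$ so that every ball of radius $c$ in $M$ contains all these names. Call a vertex of $M_i$ good if its wide view is isomorphic to that of the representative with its name. Suppose the ball of radius $c$ about $v$ in $M_i$ is good. The view of $v$ shows that each vertex at distance $c+1$ shares its name with a vertex of this ball, so it is good by stability. Starting from a representative, we see that all of $M_i$ is good.

If (L4) failed then arbitrarily many components would share a neighbourhood. They would lie in a large $(k+\ell)$-bundle near $o_i$.

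Suppose there is a move. Choose one site from each orbit, and take their finitely many images under the stabiliser of the root. By compactness, for large $t$ these form a rule of range $t$. Applying this rule at all vertices with the name of the root carries out the move. Increasing $t$ and using compactness in $L'$, we obtain (V1) and (V2). These conditions only involve a bounded view, so $o_i$ is a candidate for large $i$. This is a contradiction.
\end{proof}

\begin{observation}\label{periodic}
Suppose that $L$ has finitely many orbits and finitely many hubs. Let $D$ be large, let $i$ be large in terms of $D$, and let $K$ be the $D$-component of $o_i$ in $G_i$. Then $K$ is neither a ring nor a crystal.
\end{observation}

\begin{proof}
The subgroup of $\Gamma$ fixing every hub has finitely many orbits, so each ball of radius $D$ in $L_0$ is adjacent to all the hubs. By (L3), $K$ has the same bounded views as $L_0$. So adjacent vertices of $K$ see the same outside neighbours within distance $D$, and $N(K)$ corresponds to the set of hubs. Since $L_0$ is infinite by (L2), $|K|\to\infty$. If $K$ were a ring or a crystal then $o_i$ would lie in a large bundle.
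\end{proof}

We call $L$ \emph{thin} if for some $k$ there are arbitrarily large finite sets $X\subseteq V(L_0)$ with $|N(X)|\le k$. Otherwise $L$ is \emph{thick}, and we write $\varphi(k)$ for the largest size of such a set. We rule out these cases in turn.

\subsection{The thin case}

\begin{lemma}\label{thin}
If $L$ is thin then it has finitely many orbits and finitely many hubs, and $L_0$ has two ends.
\end{lemma}

\begin{proof}
Take the least $k$ showing that $L$ is thin. Then finite sets with fewer than $k$ neighbours have at most $s$ vertices, for some $s$. By (L4) there are arbitrarily large connected sets $X$ with $|N(X)|\le k$. Start with one of them. While $X$ has a translate $X'\ne X$ with $|X\cap X'|>s$, replace $X$ by $X\cup X'$. Since $|N(X\cap X')|\ge k$, submodularity shows that we keep $|N(X)|\le k$.

\emph{The process stops.} Suppose it stops for arbitrarily large starting sets. Remove from the final set $X$ every vertex $y$ which lies in or next to another translate $X'$. There is a path from $y$ through $X'\cap X$ to a vertex of $X'\cap N(X)$. It has length at most $s+1$, and each vertex of $X'$ has at most $s+k$ neighbours in $X$. So we remove at most $k(s+k+1)^{s+1}$ vertices.

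By (L4), what remains has a large component. So we get connected sets $X_1,X_2,\ldots$ of increasing size, with boundedly many neighbours, such that distinct translates of $X_j$ are disjoint and non-adjacent.

Enumerate each $N(X_j)$. Let $\Lambda_j$ be the group of those permutations of the enumeration which extend to automorphisms of the piece on $X_j$, ignoring the names on $N(X_j)$. We may assume that $|N(X_j)|$ and $\Lambda_j$ do not depend on $j$. Label each vertex of $X_j$ by its set of neighbours in $N(X_j)$. By (T4), some $X_j$ is a labelled minor of a later $X_l$.

Replace every translate of $X_l$ by a copy of the piece on $X_j$, with its colours copied into the reserved palette. This is well defined because $\Lambda_j=\Lambda_l$. An automorphism of the result maps copies to copies, inducing elements of $\Lambda_j=\Lambda_l$, so it preserves records. This is a move, contradicting (L5).

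\emph{The process does not stop.} So some starting set gives an infinite increasing sequence of connected sets, each with at most $k$ neighbours. These sets use only the names of the starting set. So their vertices, and their ordinary neighbours, have bounded degree. Hence they contain arbitrarily large balls of $L_0$. It follows that $L_0$ has finitely many orbits, and that there are at most $k$ hubs.

Each of these sets has a neighbour in an infinite component of its complement in $L_0$. Translate that neighbour into a fixed finite set and take a pointwise limit. We obtain an infinite set with at most $k$ neighbours and an infinite complement, so $L_0$ has at least two ends. A locally finite connected graph with finitely many orbits and more than two ends is non-amenable \cite{woess}, which (L2) forbids.
\end{proof}

\begin{lemma}\label{nottwoended}
$L$ is thick.
\end{lemma}

\begin{proof}
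Otherwise Lemma \ref{thin} applies. We show that the component $K$ of Observation \ref{periodic} is a ring. Here $O(1)$ depends only on $L$.

Since $L_0$ has two ends and finitely many orbits, some $g\in\Gamma$ generates a group which acts freely on $L_0$ with finitely many orbits (see \cite{halin,woess}). Choose a set $T$ of orbit representatives, and give the vertices of $g^jT$ \emph{height} $j$. Height is a quasi-isometry from $L_0$ to $\mathbb Z$. Distances from a fixed vertex vary by $O(1)$ within each height, and a path cannot skip more than $O(1)$ heights. So the spheres of $L_0$ have size $O(1)$.

Fix a large $\ell$ and a much larger $t$. A \emph{chart} is an isomorphism from a $t$-view of $L$ to a $t$-view of $K^+$. By (L3), every $v\in K$ is the image of the centre of a chart, and we may take this centre in $T$. Move the centre repeatedly by $g$, and likewise by $g^{-1}$. At each new centre, (L3) and compactness give a chart which agrees with the previous one on the $\ell$-view. Together these charts give a covering map $\pi:L\to K^+$, with $v\in\pi(T)$, which agrees with a chart on every ball of radius $\ell/2$. In particular the breadth first search layers of $K$ have size $O(1)$.

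Let $U$ be the set of vertices with heights in $[0,m]$, where $m$ is maximal such that $\pi$ is injective on $U$. Lifting paths shows:
\begin{quote}
($*$) if $y\ne y'$, $\pi(y)=\pi(y')$ and $y$ is within distance $c$ of $U$, then $y'$ is within distance $c$ of the complement of $U$.
\end{quote}
Some $x$ of height $m+1$ and some $x'\in U$ have the same image. They are far apart, so by ($*$) $x'$ has height $O(1)$. By compactness there is a $\gamma\in\Gamma$ with $\gamma x=x'$ and $\pi\gamma=\pi$ on a large ball about $x$. By injectivity, $\gamma$ maps the part of this ball in $U$ to the outside of $U$. So $\gamma$ does not exchange the two ends.

Hence $\gamma$ maps a band of heights at distance $O(1)$ above $U$ into $U$, and $\gamma^{-1}$ does the same for a band below $U$. We take these bands so wide that no edge jumps over them. Let $U^+$ consist of the bands and everything between them. Then $\pi(U^+)$ is closed under adjacency in $K$, so it is all of $K$. By ($*$), $\pi$ only identifies vertices of $U^+$ within distance $O(1)$ of its two ends.

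So the pair $(K^+,v)$, with the hubs labelled, is determined by $m$ and a bounded amount of further information. Also $|K|$ determines $m$ to within $O(1)$. Hence there are $O(1)$ orbits, and $K$ is a ring when $D$ is large.
\end{proof}

\subsection{Skeletons}

To deal with the thick case we need an invariant way of removing cuts of size at most three. Let $J$ be a finite graph and $B\subseteq V(J)$. All the sets in this subsection avoid $B$.

A \emph{pocket} is a maximal connected set with at most two neighbours. Delete the pockets, and for each one with two neighbours make these adjacent. In the resulting graph $J_1$, a \emph{flap} is a maximal non-empty set with at most three neighbours. Identifying each flap to a vertex gives the \emph{skeleton}.

\begin{lemma}\label{skeleton}
Pockets are disjoint and non-adjacent. Every non-empty set has at least three neighbours in $J_1$. Flaps are disjoint, and at most one edge of $J_1$ joins any two of them. In the skeleton, a set with at most three neighbours has at most four vertices, and a non-empty set with at most two neighbours is the interior of an induced path.
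\end{lemma}

\begin{proof}
If two connected sets meet and neither contains the other, their intersection has at least two neighbours. So if both have at most two neighbours then, by submodularity, so does their union. The same is clear if they are disjoint and adjacent. This proves the first claim. A connected set with at most two neighbours in $J_1$ would, together with the pockets attached to it, lie in a pocket. This proves the second.

Submodularity now shows that flaps are disjoint. The union of flaps $X,X'$ has at least four neighbours and at most $6-|N(X)\cap X'|-|N(X')\cap X|$. So at most one edge joins them, and each flap has degree three in the skeleton.

Let $X$ be a set with at most three neighbours in the skeleton. While a neighbouring flap has two or more edges to $X$, \emph{absorb} it into $X$. This does not increase $|N(X)|$. Each neighbouring flap then attaches to the preimage of $X$ at one vertex. Removing these vertices from the preimage leaves a set with at most three neighbours in $J_1$, which lies in one flap. So $|X|\le4$.

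If $X$ has at most two neighbours, consider the union of its preimage and the neighbouring flaps. By the second claim and the maximality of flaps, this union has at least four neighbours. So $X$ has two non-adjacent flaps as neighbours, with one edge to each. Removing the attachment vertices from the preimage now leaves nothing, and the last claim follows.
\end{proof}

So away from $B$ the skeleton behaves like a subdivision of a simple 3-connected graph. A flap is \emph{big} if it has more than one vertex. A vertex of $J_1$ is \emph{pinned} if it lies in no big flap or is an end of an edge between two flaps. The action of an automorphism on the skeleton determines its action on the pinned vertices.

\subsection{A patch whose faces are invariant}

Given a number $s$, a vertex of $L$ is \emph{light} if it is ordinary and has degree at most $s$. Otherwise it is \emph{heavy}.

\begin{lemma}\label{patch}
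For every $R$ there are a number $s$, a $\Gamma$-invariant graph $\Pi$ obtained from part of the light subgraph of $L$ by the skeleton construction, and a plane subgraph $\Pi_0$ of $\Pi$ bounded by a cycle, such that:
\begin{enumerate}
\item[(i)] $\Pi_0$ has more than $R$ vertices, its interior contains a ball of $\Pi$ of radius $R$, and it attaches to the rest of $\Pi$ only along its outer cycle,
\item[(ii)] at most $\alpha$ heavy vertices are adjacent to the vertices, flaps and pockets belonging to $\Pi_0$, and
\item[(iii)] an automorphism of $\Pi$ which maps an interior vertex $v$ of $\Pi_0$ to an interior vertex maps the faces at $v$ to faces.
\end{enumerate}
\end{lemma}

Part (iii) needs care because the faces may be very long, so the image of a face could leave $\Pi_0$.

\begin{proof}
Let $w$ be large in terms of $R$, $\alpha$ and $\varphi$. Take $F$ from (L2), with a ratio which is small in terms of all the constants below. Apply (T5) to $H=L[F\cup N(F)]$.

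\paragraph{Finding many walls.} For a node $t$, the \emph{attachments} of a component of $H-V_t$ are its neighbours outside $A_t$. Let $J_t^+$ be the graph embedded in $\Sigma_t$ with two additions. We join consecutive vertices along each cuff. In each facial triangle which is the set of attachments of a component, we put a \emph{star vertex} adjacent to the three corners.

Obtain $J_t$ from $J_t^+$ by deleting every torso edge which is not an edge of $H$ and whose ends are not the set of attachments of a component. Away from the cuffs, $J_t$ is a minor of $H$. A vertex is embedded for at most one $t$, so the graphs $J_t$ have $O(|F|)$ vertices in all.

Every subgraph of $J_t$ of large enough tree width contains a large wall, drawn in a disc which is bounded by its perimeter and avoids the cuffs (see \cite[Section 4]{dkmw}). We ask for walls containing two subwalls which have $w$ layers and disjoint discs.

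Apply (T2), for graphs of bounded genus, to the disjoint union of the $J_t$. Suppose fewer than $\epsilon|F|/c(\epsilon)$ of the resulting components contain such a wall. Then deleting $O(\epsilon|F|)$ vertices leaves every $J_t$ with tree width bounded independently of $\epsilon$. Form $Z\subseteq V(H)$ from the deleted vertices by replacing each cuff vertex with its bag and each star vertex with its neighbours, and adding $N(F)$.

Make the same replacements in a tree decomposition of what is left of $J_t$, and add $A_t$ to all its bags. Outside $Z$, the neighbourhood of each component of $H-V_t$ now lies in one bag. So these decompositions combine, from the leaves upwards, to show that $H-Z$ has bounded tree width. By (T3) and thickness, $|F|=O(\epsilon|F|)$, which is false for small $\epsilon$. So there are $\eta|F|$ disjoint walls, where $\eta>0$ does not depend on $F$.

\paragraph{Finding small discs in one torso.} The \emph{territory} of a disc in $\Sigma_t$ consists of the vertices of $H$ drawn in it, together with the vertices outside $V_t$ in the subtree of each child which contains a vertex drawn in its interior. The territories of our walls and subwalls are nested or disjoint. Each wall has two disjoint subwalls, so counting leaves in the nesting forest gives $\eta|F|$ subwalls with disjoint territories. Half of these have at most $s-\alpha$ vertices, for some $s$ independent of $F$.

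At most $2|N(F)|$ nodes carry a wall. To see this, mark the top node of each vertex of $N(F)$. Suppose $t$ carries a wall, is unmarked, and has at most one child $t'$ with a marked node in its subtree. The vertices outside $V_{t'}$ whose top nodes are in the subtree of $t$ but not that of $t'$ form a subset of $F$ with at most $2\alpha$ neighbours. This set has more than $\varphi(2\alpha)$ vertices, which is impossible.

Let $B$ be the set of vertices of a territory on the boundary of its disc. The \emph{surroundings} of the territory are the vertices reachable from its other vertices by light paths of length at most $s^3$. Each vertex lies in the surroundings of boundedly many territories. Discard a territory if it or its surroundings meet $N(F)$, or if its surroundings contain an apex of its node. This loses $O_s(|N(F)|)$ territories.

So some node $t$ has $m=(2\alpha+1)^2$ remaining territories with disjoint surroundings. In each of them the vertices outside $B$ are light, and their neighbours outside the territory are heavy vertices of $A_t$. This will give (ii).

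\paragraph{The skeleton of a territory.} Take the skeleton of each of these $m$ territories relative to its set $B$. Components of $H-V_t$ with at most two attachments lie in pockets. What remains of the components at one triangle lies in one flap. So the skeleton is a minor of $J_t^+$, and we can draw it in $\Sigma_t$ in place of the territory. Two disjoint paths cannot both pass through a flap, so the inner layers of the wall survive as concentric cycles.

By thickness, pockets and flaps have at most $\varphi(\alpha+3)$ vertices. So, far from $B$, they are determined by balls of bounded radius in the light subgraph, and they are defined consistently on all translates. Number the layers from the centre. Let $\Pi_0$ be the part of the skeleton bounded by layer $R+2$. Let $\Pi$ be the union of the translates of the part bounded by layer $R+25\alpha+10$. Then (i) and (ii) hold. We show that (iii) holds for one of the $m$ territories.

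\paragraph{A property of faces.} Call an induced cycle $C$ of $\Pi$ \emph{wreathed} if the edges leaving it have a cyclic order, consistent with the order of their ends on $C$, as follows. The outer ends of each two consecutive edges are joined by a path in $\Pi-C$, no vertex lies on more than 12 of these paths, and $C$ and the paths have at most $s$ vertices in all. Automorphisms preserve this property.

Every face $C$ of $\Pi_0$ is wreathed. By Lemma \ref{skeleton} it is an induced cycle, and each face touching it does so in a single path. The remainders of these faces are the required paths. Suppose a vertex $y$ lies on $k\ge3$ of them. There is a closed curve through $y$, two of these faces and $C$, which meets three vertices and separates the other $k-2$ faces from $B$. It encloses at most four vertices, and hence at most ten faces.

Conversely, a wreathed cycle which stays within layer $R+25\alpha+2$ is a face, because it has no chords and all the edges leaving it are on one side. So if (iii) fails, some wreathed cycle $C$ crosses $25\alpha$ concentric cycles.

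At each crossing there is a subpath of $C$ from which the concentric cycle leaves on both sides of $C$. So two edges which leave this subpath, and are consecutive in the wreath order, are on opposite sides. Their path in $\Pi-C$ closes up, along the subpath, to a cycle which crosses $C$ exactly once. We get $25\alpha$ such cycles, using different paths of the wreath.

\paragraph{Using the genus.} Lift these cycles and $C$ to $L$. They lie in the surroundings, and so in $H-A_t$. We map them to closed curves in $\Sigma_t$. In the $m$ discs we use the drawn skeletons. Elsewhere we replace passages outside $V_t$ by torso edges. We map each vortex vertex to a cuff vertex whose bag contains it, and each vortex edge to an arc of the cuff which only passes vertices whose bags contain one of its ends. Disjoint paths now meet only on the cuffs.

Follow the image of $C$ both ways from $\Pi_0$ until it reaches a cuff or closes up. This gives an arc or a closed curve. Counting intersections with it defines a linear form $\lambda$ on $H_1(\Sigma_t;\mathbb Z_2)$. The bags at the ends of the arc contain at most $2\alpha$ vertices, which lie on at most $24\alpha$ paths of the wreath. So one of our $25\alpha$ cycles, say $z$, avoids them, and $\lambda(z)=1$.

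Suppose (iii) fails for all $m$ territories. Then we get $\lambda_k,z_k$ with $\lambda_k(z_k)=1$ for $1\le k\le m$. The surroundings are disjoint, so for $l\ne k$ we have $\lambda_k(z_l)=0$ unless $z_l$ meets an end bag of the $k$th arc. For each $k$ this happens for at most $2\alpha$ values of $l$. Greedily, the matrix $(\lambda_k(z_l))$ has a triangular submatrix of order $m/(2\alpha+1)=2\alpha+1$ with unit diagonal. But $H_1(\Sigma_t;\mathbb Z_2)$ has dimension at most $2\alpha$.
\end{proof}

\subsection{The quotient of the patch}

Let $\rho$ be large in terms of $h$, and let $R=1000d\rho+\varphi(\alpha)$. Apply Lemma \ref{patch} with $10R$ in place of $R$.

Consider a component of the subgraph of $\Pi$ induced by finitely many orbits. It is made from finitely many names by an invariant construction of bounded range. By (L3), the same construction in $G_i$ gives a \emph{finite model}. This is a finite connected graph with no $K_h$ minor whose balls, up to any prescribed radius, are those of the component. It inherits any invariant labelling of bounded range.

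Take an edge at the centre of the ball in $\Pi_0$. Applying (T1) to a finite model for the orbits of its ends, we see that one end, which we call $p$, has at most $2d$ neighbours in the orbit of the other.

The \emph{level} of a vertex of $\Pi$ is its distance from the orbit of $p$. Let $M$ be the component containing $p$ of the subgraph induced by the levels up to $\rho$. By Lemma \ref{patch}(iii), translating the drawing near $p$ gives $M$ a well defined combinatorial embedding, which agrees with the drawing of $\Pi_0$.

A \emph{flag} is a vertex, an edge at it, and a side of that edge. Gluing one triangle for each flag of $M$ gives a surface, with an ideal point for each infinite face. Let $\bar\Gamma$ be the group induced on the flags by the stabiliser of $M$ in $\Gamma$. It acts freely on the flags, with finitely many orbits.

The quotient $O$ is a compact surface, whose boundary is the image of the mirrors of the reflections in $\bar\Gamma$. A point of $O$ is \emph{singular} of order $k\in\{2,3,\ldots,\infty\}$ if it is the image of a centre of $k$-fold rotation, where ideal points have order $\infty$. As usual,
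\[
\orb(O)=\chi(O)-\sum_{\text{interior}}\Bigl(1-\frac1k\Bigr)-\frac12\sum_{\text{boundary}}\Bigl(1-\frac1k\Bigr),
\]
where the sums are over the singular points.

\begin{lemma}\label{euler}
$\orb(O)\ge-1/100$. So $\chi(O)\ge0$ and there are at most eight singular points.
\end{lemma}

\begin{proof}
A finite model of $M$ is embedded in a closed surface $\hat\Sigma$. It has the same number $N$ of flags for each triangle of $O$, and hence at most $N$ copies of $p$. Counting vertices, edges and faces, we see that $\chi(\hat\Sigma)/N$ tends to $\orb(O)$ as the prescribed radius of the model grows.

Choose a maximal set of copies of $p$ at pairwise distance more than $R$. Partition the model into trees of radius at most $R+\rho$ about them. Every vertex is within distance $\rho$ of a copy of $p$. So if there are two or more centres, each has at least $R/(10\rho)$ copies within distance $R/2$. By (T1), at most $10d\rho N/R\le N/100$ pairs of trees are adjacent.

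So the cycle space is spanned by at most $N/100$ cycles together with cycles of length at most $4(R+\rho)+2$. A cycle this short corresponds to a cycle in $\Pi_0$, and so is a sum of faces. Hence $\dim H_1(\hat\Sigma;\mathbb Z_2)\le N/100$, and $\chi(\hat\Sigma)\ge-N/100$.
\end{proof}

\subsection{Finding a move when there are many levels}

In this subsection we assume that some vertex has level $\rho$, and obtain a contradiction. Take a path $p=v_0,v_1,\ldots,v_\rho$ in which $v_j$ has level $j$. We only consider indices $j\le\rho-10$ which are multiples of 20. Such an index is \emph{clean} if no vertex of $\Pi$ within distance 3 of $v_j$ is a big flap, has a pocket attached, or has a heavy neighbour. Near $v_j$, the graph $\Pi$ then coincides with $L$ and has minimum degree at least three.

\begin{lemma}\label{clean}
At most $\alpha+4d\,\alpha!$ indices are not clean.
\end{lemma}

\begin{proof}
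If $j$ is not clean then one of the following operations is available within distance 5 of $v_j$.
\begin{enumerate}
\item[(a)] Take a pocket whose light neighbours are pinned. Delete all pockets with this set of light neighbours, joining these neighbours if there are two.
\item[(b)] Take a big flap with no pocket as in (a) attached. Shrink it and its attached pockets to one vertex, dropping the edges to heavy vertices.
\item[(c)] Take a vertex which is not in or next to a big flap, has no pocket attached, and has a heavy neighbour. Drop its edges to heavy vertices.
\end{enumerate}
Let $X_j$ be the corresponding site, and let $L_j'$ be the result of carrying out all its translates. By Lemma \ref{skeleton} this family is admissible. In (b), we merge a connected flap. A disconnected flap is adjacent to no other flap, so we can replace it. All supports consist of new, pinned and heavy vertices.

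Every automorphism of $L_j'$ induces an automorphism of $\Pi$ which preserves the orbits of $\Gamma$. Indeed, the names show which vertices lie in pockets and which in flaps. By the absorption argument of Lemma \ref{skeleton}, the flaps are still the maximal sets of flap vertices with three neighbours.

Let $A$ be the set of heavy vertices adjacent to the vertices, flaps and pockets within distance $\rho$ of $p$. Then $|A|\le\alpha$. Fix one such edge for each vertex of $A$, and ignore the at most $\alpha$ indices whose operations destroy one of these edges. For the remaining indices, $L_j'$ has the connectivity required of a move.

By (L5), some automorphism $\beta_j$ of $L_j'$ maps a record to something which is not a record. The group $\Gamma$ acts on $L_j'$ and preserves records. Composing with its elements on both sides, we may assume that this is the record of $X_j$ and that $\beta_j$ fixes $p$.

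By Lemma \ref{patch}(iii), the action of $\beta_j$ on the ball of radius $\rho$ about $p$ is determined by the image of one flag. By the choice of $p$ there are at most $4d$ possible images. Also $\beta_j$ permutes $A$. So if more than $4d\,\alpha!$ indices remain, some $\beta_j$ and $\beta_l$ with $j\ne l$ agree on this ball and on $A$.

The two operations take place at different levels, so $L_l'$ contains all the translates of $X_j$ unchanged. Hence $\beta_l$ maps the record of $X_j$ to the record of a translate. But then so does $\beta_j$, a contradiction.
\end{proof}

\begin{lemma}\label{fewlevels}
No vertex has level $\rho$.
\end{lemma}

\begin{proof}
Suppose a finite set of ordinary vertices has distinct names and equal stabilisers. Then its translates are equal or disjoint and satisfy (S1). If we merge them, each record can be read from the colours of the edges at the new vertex. So by (L5):
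\begin{quote}
($**$) no such set with two or more vertices is connected, and no non-empty collection of such sets, with disjoint sets of names, can be merged using helpers.
\end{quote}
In particular, adjacent vertices in different orbits have different stabilisers.

Call a vertex of $M$ \emph{free} if its stabiliser in $\bar\Gamma$ is trivial. For clean $j$, let $x_j=v_j$, unless $v_j$ is not free and has a free neighbour, in which case let $x_j$ be that neighbour. Then $x_j$ has a neighbour in another orbit, and no such neighbour is free. Let $W_j$ be the image in $O$ of the edges at $x_j$. The sets $W_j$ are connected and disjoint. All but eight of them avoid the singular points, and these meet the boundary of $O$.

\paragraph{Finding two mirrors.} We claim that some $W_j$ lies in a disc $Q\subseteq O$ which has no singular point and meets the boundary of $O$ in at most two arcs. Take disjoint regular neighbourhoods of the $W_j$. Call one of their frontier curves trivial if it cuts off a disc which has no singular point and at most one boundary arc. If some $W_j$ lies in such a disc, the claim holds.

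Otherwise, cut $O$ along the non-trivial curves. The $W_j$ lie in different regions. By Lemma \ref{euler} and the additivity of Euler characteristic, all but boundedly many regions are annuli or rectangles between parallel curves, with no singular point. Such annuli avoid the boundary of $O$. Since $\rho$ is large, Lemma \ref{clean} shows that some $W_j$ lies in such a rectangle. This proves the claim.

Put $x=x_j$ and lift $Q$ to a disc $\tilde Q$ containing $x$. The boundary arcs lift to arcs fixed by reflections $\sigma$ and $\tau$, which may be equal. Different points of $\tilde Q$ lie in different orbits. For $g\in\{\sigma,\tau\}$, let $U_g$ be the set of neighbours of $x$ in $\tilde Q$ whose stabiliser is $\{1,g\}$. Up to the stabiliser of $x$, each edge at $x$ either goes to $U_\sigma\cup U_\tau$, or crosses one of the two mirrors and goes to $\sigma x$ or $\tau x$.

If $u\in U_g$ then $gx\ne x$ by ($**$). The edges between the orbits of $x$ and $u$ form a single orbit, so $x$ and $gx$ are the only neighbours of $u$ in the orbit of $x$.

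\paragraph{A redundant edge.} Suppose that $x$ is adjacent to $gx$ and that $U_g$ contains a vertex $u$. Drop all translates of the edge between $x$ and $gx$, using the translates of $\{x\}$ as sites. The dropped edges join exactly those pairs of new vertices which have a common neighbour with the name of $u$. So automorphisms preserve the records, and this is a move.

\paragraph{No redundant edge.} Otherwise, merge the translates of each $U_g$ which has at least two vertices. If $x$ is free, it is left with at most one neighbour for each of $\sigma$ and $\tau$. If not, say $\sigma x=x$. Then $U_\sigma$ is empty and $U_\tau$ is not, so the neighbourhood of $x$ is $U_\tau\cup\sigma U_\tau$. In both cases $x$ is left with degree at most two.

Since $x$ had degree at least three, we have merged something. The vertices $x$ and $gx$ are helpers for $U_g$. This contradicts ($**$).
\end{proof}

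\subsection{Finding a crystal when there are few levels}

\begin{proof}[Proof of Theorem \ref{progress}]
By Lemma \ref{fewlevels}, $M$ is the skeleton of a whole component of the light subgraph, and all its faces are finite.

Let $A(v,r)$ be the set of heavy vertices adjacent to the vertices, flaps and pockets within distance $r$ of $v$ in $M$. Since $|A(p,R)|\le\alpha$ and we may take $d\ge\alpha$, there is an $r$ with $A(p,r)=A(p,r+2\rho+1)$. If $p'$ is a translate of $p$ within distance $2\rho+1$, then $A(p',r)\subseteq A(p,r)$, and the two sets have the same size. Steps of this length connect all the translates of $p$ in $M$. So they all have the same set $S=A(p,r)$, and the component has no other heavy neighbours.

Since $M$ has more than $\varphi(\alpha)$ vertices, it is infinite. So the vertices of $S$ have infinite degree and are hubs, and the component is all of $L_0$. Thus $L$ has finitely many orbits and finitely many hubs.

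We use the classification of compact 2-orbifolds \cite[Chapter 13]{thurston}. If $\orb$ is negative then it is at most $-1/84$. Otherwise the orbifold fundamental group is finite or is a plane crystallographic group. By Lemma \ref{euler}, $\bar\Gamma$ is a quotient of such a group.

Let $Z$ be the set of pinned vertices. It is a non-empty union of name classes, and the components of $L_0-Z$ have bounded size. The group $\hat\Gamma$ which $\Gamma$ induces on $Z\cup S$ is a quotient of a subgroup of $\bar\Gamma\times\mathrm{Sym}(S)$. So it has a normal abelian subgroup $\langle a,b\rangle$ of finite index, and the vertices of $Z$ have finite stabilisers in it.

Choose a tuple from $Z\cup S$ which contains $S$, has trivial stabiliser in $\hat\Gamma$, and is long enough that its translates satisfy (C1). Its orbit $\Omega$ can be identified with $\hat\Gamma$. By compactness, for large $D$ the type of a tuple, or of an overlapping pair of tuples, determines its orbit. So $\Omega$ is the set of all tuples of one type, and each generator acts on it as right multiplication by an element of $\hat\Gamma$. These elements generate $\hat\Gamma$ because $L_0$ is connected. So (C1)--(C3) hold in $L$ for large $D$.

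Each of these conditions follows from finitely many statements about bounded views. For the bound on the number of orbits in (C3), use the relations which write a coset representative times a generator as a coset representative times a word in $a$ and $b$. By (L3), the conditions hold in the component $K$ of Observation \ref{periodic}. So $K$ is a crystal, which is the final contradiction.
\end{proof}

\section{The Uncompaction Procedure}\label{uncompaction}

It remains to verify (iii) in Algorithm \ref{compactor}. We are given an ordering of $V(G')$. We first list the vertices of $G$ which survive in $G'$, in this order, and then add the others as follows. The table records the original colour behind each refined name, so Lemma \ref{naming} needs no further undoing.

\paragraph{Undoing a local step.} Sort the sites lexicographically by their supports. Order the vertices of each site so as to give the least description of its record relative to its ordered support. This takes linear time.

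The table and $G'$ determine the window of each anchor $w$ in a support, and give a stored copy of that window with records. By (V2), all isomorphisms from the stored copy to the window produce the same records. Every support contains an anchor. So the labelled graph $G'$ and the table determine all the records, and hence their least descriptions. By Observation \ref{recover} they determine the labelled graph $G$.

\paragraph{Undoing a bundle step.} For each bundle, take the first of the vertices which replaced it. The colours of its edges order $S$. List the bundle in the labelling we computed for this ordering, and take the bundles in the order of their first vertices. Each labelled bundle is described by its code $\kappa$, which is in the table.

\begin{proof}[Proof of Theorem \ref{main}]
Given $G$, try $j=1,2,\ldots$ in turn. If $|V(G)|\le j$, return an ordering which gives the least labelled graph. Otherwise run \textsc{Canonical Compactor}. At its first success, label $G'$ recursively and uncompact.

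Isomorphic inputs stop at the same $j$, and give the same table and isomorphic graphs $G'$. By induction and (iii), they give the same labelled graph.

Suppose $G$ has no $K_h$ minor, where we may assume $h\ge4$. By (ii), neither has any later graph. By Theorem \ref{progress}, we never pass some $j=j(h)$. So each iteration takes linear time and shrinks the graph by a factor of $1-1/j(h)$ or better. The total time is $O_h(\|G\|)$, which is $O_h(n)$ by (T1).
\end{proof}

\end{document}
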